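\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Unique continuation and the size of the free boundary\\ for the Signorini problem in $C^1$ domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the free boundary of the Signorini problem has codimension at least two in any $C^1$ domain, for any symmetric elliptic operator in divergence form with Lipschitz coefficients. In $C^{1,\beta}$ domains, $\beta>0$, solutions have finite vanishing order and homogeneous blowups at every point. Both results come from a boundary unique continuation principle that uses only the inequality $u\,u_\nu\le 0$. It extends Tolsa's theorem from the Dirichlet condition to Neumann, Robin, mixed and unilateral conditions. The proof rests on a Carleman estimate, which takes the place of Almgren's formula at high frequency, and on a simplex lemma in codimension two. The latter also gives propagation of smallness for gradients from sets of any dimension larger than $n-2$.
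\end{abstract}

\section{Introduction}

This paper concerns the free boundary of the Signorini problem when the hypersurface that carries the obstacle has little regularity. The data are
\[
\begin{array}{rl}
\text{a connected open set} & \Omega\subset\R^n,\quad n\ge2,\\
\text{a hypersurface} & M,\ \text{relatively open in }\partial\Omega,\\
\text{an operator} & L=\dv(a(x)\nabla\,\cdot\,),
\end{array}
\]
where the matrix $a$ is symmetric, uniformly elliptic and Lipschitz. A function $u\in H^1(\Omega)$ solves the Signorini problem if it minimizes $\int a\nabla u\cdot\nabla u$ among the functions that are nonnegative on $M$ and agree with $u$ outside a compact subset of $\Omega\cup M$. With $u_\nu$ denoting the outer conormal derivative, this means
\[
Lu=0\ \text{ in }\Omega,\qquad u\ge0,\quad u_\nu\ge0,\quad u\,u_\nu=0\ \text{ on }M .
\]
The free boundary is the boundary, relative to $M$, of the contact set $M\cap\{u=0\}$.

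We call $M$ \emph{$\delta$-flat} if near each $x_0\in M$, in some affine coordinates in which $a(x_0)=I$, the set $\Omega$ is the region above the graph of a function with Lipschitz constant at most $\delta$. The boundary of a $C^1$ domain is $\delta$-flat for every $\delta>0$. The main result is the following.

\begin{theorem}\label{thm:main}
Let $u\not\equiv0$ solve the Signorini problem.

\emph{(a)} If $\Omega$ is of class $C^1$ along $M$, every compact subset of the free boundary has upper Minkowski dimension at most $n-2$. More generally, for each $\epsilon>0$ there is $\delta=\delta(n,\epsilon)>0$ such that this dimension is at most $n-2+\epsilon$ when $M$ is $\delta$-flat.

\emph{(b)} If $\Omega$ is of class $C^{1,\beta}$ along $M$ for some $\beta>0$, then $u$ vanishes to a finite order $\kappa$ at every free boundary point. Every $L^2$-normalized blowup at that point is a nonzero solution in a half space, homogeneous of degree $\kappa$, and $\kappa=3/2$ or $\kappa\ge2$.
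\end{theorem}

The solution $\mathrm{Re}(x_1+ix_n)^{3/2}$ shows that $n-2$ is optimal. To our knowledge it was not known that the free boundary has zero surface measure, even for the Laplacian in a $C^{1,\beta}$ domain.

For the Laplacian and a hyperplane, the optimal regularity of $u$ is due to Athanasopoulos and Caffarelli \cite{AC}. The free boundary was studied through Almgren's monotonicity formula in \cite{ACS,GP,FrS}, and Focardi and Spadaro \cite{FS} proved that it is rectifiable with locally finite $(n-2)$-dimensional measure. Guillen \cite{G} considered the optimal regularity for variable coefficients and $C^{1,\beta}$ hypersurfaces, $\beta>1/2$, using a truncated Almgren formula, and proposed to study the free boundary in that generality. The theory with variable coefficients has since been developed in \cite{GS,KRS,RS,AF}. Andreucci and Focardi \cite{AF} treat the whole free boundary for Lipschitz coefficients and a hyperplane, which corresponds to $M\in C^{1,1}$. Below that regularity the known results concern points of finite vanishing order. The reason is that flattening a $C^{1,\beta}$ hypersurface produces H\"older coefficients, for which unique continuation can fail \cite{P}. Without flattening, Almgren's formula contains the integral of $(x\cdot\nu)(u_\nu^2-|\nabla_\tau u|^2)$ over $M$, and this has no sign even in a star-shaped domain.

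Theorem \ref{thm:main} has no analogue for general smooth obstacles, nor for the two-sided problem of \cite{G}. If $h\ge0$ is smooth, then $u=1$ solves the problem with obstacle $1-h$, and $u=x_n$ solves the two-sided problem with zero obstacle on $\{x_n=h(x')\}$. In both cases the contact set is $\{h=0\}$, an arbitrary closed set.

The part of our proof that deals with high vanishing orders uses very little of the boundary condition. We say that a solution $u\in H^1(\Omega)$ of $Lu=0$ is \emph{dissipative} on $M$ if
\begin{equation}\label{eq:diss}
\int_\Omega a\nabla u^{+}\cdot\nabla\eta\le0\qquad\text{and}\qquad\int_\Omega a\nabla u^{-}\cdot\nabla\eta\le0
\end{equation}
for all nonnegative $\eta\in H^1$ with compact support in $\Omega\cup M$. This is a weak form of $u\,u_\nu\le0$. It holds for the Dirichlet, Neumann and Signorini conditions, for Robin conditions with nonnegative coefficient, and for any measurable mixture of these.

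\begin{theorem}\label{thm:uc}
There is $\delta=\delta(n)>0$ with the following property. If $M$ is $\delta$-flat and $u\not\equiv0$ is dissipative on $M$, then almost every point of $M$ has a neighborhood in which $u$ does not change sign. Moreover, the set of $x\in M$ such that $u(y)=o(|y-x|)$ as $y\to x$ nontangentially has zero surface measure.
\end{theorem}

Thus $u$ and $\nabla u$ cannot vanish together on a subset of $M$ of positive measure. Without a boundary condition this is false when $n\ge3$, even in a half space, by an example of Bourgain and Wolff \cite{BW}. For the Dirichlet condition the question goes back to Lin \cite{Lin}. It was settled for convex domains in \cite{AEK}, for Dini domains in \cite{AE,KN}, and for $C^1$ domains and small Lipschitz constants by Tolsa \cite{T}. Gallegos \cite{Ga} treated Lipschitz coefficients and bounded by $n-1-c$ the dimension of the set where $u$ changes sign. Our proof of Theorem \ref{thm:main}(a) lowers this bound to $n-2+\epsilon$, and gives the same bound for the Neumann condition.

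From \cite{T,LMNN} we take the plan of showing that a large doubling index drops in most smaller balls, which originates in Logunov's work \cite{Lo}. Those papers use Almgren's formula on star-shaped pieces of the domain. We use instead a Carleman weight that increases into the domain, as Lebeau and Robbiano \cite{LR} and Cornilleau and Robbiano \cite{CR} did for Neumann and mixed conditions on smooth boundaries, and we control the rough boundary by a Liouville theorem at the scale of the wavelength. We also need a version of Logunov's simplex lemma for simplices that lie in a hyperplane. That lemma has a consequence in the interior.

\begin{theorem}\label{thm:grad}
Let $Lu=0$ in $B_2$, let $\alpha>n-2$, and let $E\subset B_1$ have Hausdorff content $\mathcal H^\alpha_\infty(E)\ge m_0>0$. Then
\[
\sup_{B_1}|\nabla u|\le C\Big(\sup_E|\nabla u|\Big)^{\theta}\Big(\sup_{B_2}|\nabla u|\Big)^{1-\theta},
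\]
where $C$ and $\theta\in(0,1)$ depend only on $n,\alpha,m_0$ and the ellipticity and Lipschitz constants of $a$.
\end{theorem}

This was conjectured by Logunov and Malinnikova \cite{LM}, who proved it for $\alpha>n-1-c$. Foster and Gallegos \cite{FG} proved it for harmonic functions.

We do not prove that the free boundary has finite $(n-2)$-dimensional measure, and we say nothing about domains with large Lipschitz constant.

\section{General discussion}

Let us first check \eqref{eq:diss} for the boundary conditions listed above. In each case $u$ minimizes $\int_\Omega a\nabla u\cdot\nabla u+\int_Mj(x,u)$, where $j(x,\cdot)$ takes values in $[0,\infty]$, is nonincreasing on $(-\infty,0]$ and is nondecreasing on $[0,\infty)$. Comparing $u$ with $(u^+-t\eta)^+-u^-$ shows that the Dirichlet energy of $u^+$ is at most that of $u^+-t\eta$. Letting $t\to0^+$ gives the first inequality in \eqref{eq:diss}, and the second is symmetric.

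Testing \eqref{eq:diss} with $\eta u^\pm$ and adding, we get
\begin{equation}\label{eq:energy}
\int_\Omega a\nabla u\cdot\nabla(\eta u)\le0\qquad\text{for Lipschitz }\eta\ge0\text{ with compact support in }\Omega\cup M.
\end{equation}
Hence Caccioppoli's inequality holds up to $M$. After flattening $M$ and reflecting evenly, $u^\pm$ are subsolutions of a uniformly elliptic equation, so De Giorgi's estimate gives
\begin{equation}\label{eq:DG}
\sup_{\Omega\cap B_r(x)}(u^\pm)^2\le Cr^{-n}\int_{\Omega\cap B_{2r}(x)}(u^\pm)^2 .
\end{equation}
By interior unique continuation for Lipschitz coefficients, a nonzero solution does not vanish on any open subset of $\Omega$.

Let $S(u)$ be the relatively closed set of points of $M$ in every neighborhood of which $u$ takes both signs. \emph{For a nonzero solution of the Signorini problem, $S(u)$ contains the free boundary.} Indeed, $u$ is continuous up to $M$ by the De Giorgi theory. If $u\le0$ near $x\in M$, then $u=0$ on $M$ near $x$. If $u\ge0$ near $x$, then $u$ is a subsolution of the Neumann problem there by \eqref{eq:diss}. It is always a supersolution, so Harnack's inequality for the even reflection gives $u(x)>0$.

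Since the theorems are local, we may work in the following situation.

\begin{definition}
A function $u\not\equiv0$ is a \emph{$\delta$-normalized solution} if: i) $\Omega=B_{20}\cap\{x_n>\gamma(x')\}$ and $M=B_{20}\cap\{x_n=\gamma(x')\}$, where $\gamma(0)=0$ and $|\nabla\gamma|\le\delta$; ii) $|a-I|+|\nabla a|\le\delta$; iii) $Lu=0$ in $\Omega$ and $u$ is dissipative on $M$.
\end{definition}

If $M$ is $\delta$-flat, an affine map and a dilation reduce a neighborhood of any point of $M$ to this case. We write $P=\{x_n=0\}$ and $B_r^+=B_r\cap\{x_n>0\}$. By \emph{flat coordinates} we mean $(x',x_n-\gamma(x'))$. Integrals and suprema involving $u$ are restricted to $\Omega$. Put $m(x,r)=\sup_{B_r(x)}|u|$. The \emph{doubling index} of a ball $B=B_r(z)$ with $z\in M$ is
\[
N(B)=\sup_{x\in M\cap B_{2r}(z)}\log_2\frac{m(x,8r)}{m(x,4r)} .
\]
A \emph{$c$-child} of $B$ is an open ball with center in $M\cap\overline B$ and radius in $[cr,r/2]$. Rescaling a child of $B_1$ to unit size gives again a $\delta$-normalized solution.

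We use the following standard consequences of Almgren's formula \cite{AC,ACS,FrS}. Let $U\not\equiv0$ solve the Signorini problem for the Laplacian with $M\subset P$.
\begin{itemize}
\item[(F1)] For $x\in P$, the function $\log\int_{B_r^+(x)}U^2$ is convex in $\log r$. If it is affine, $U$ is homogeneous about $x$.
\item[(F2)] $U$ is $C^1$ up to $P$, and $P\cap\{U=|\nabla U|=0\}$ has Hausdorff dimension at most $n-2$.
\item[(F3)] If $U$ is homogeneous, then it is a constant, or a multiple of $x_n$, or its degree lies in $\{3/2\}\cup[2,\infty)$.
\end{itemize}

Section 3 treats balls of bounded doubling index by compactness. In Section 4 we prove the maximum principle that replaces Almgren's formula when the index is large. In Section 5 we show that a large index drops away from a set of codimension two. Section 6 contains the proof of Theorem \ref{thm:main}, and Section 7 those of Theorems \ref{thm:uc} and \ref{thm:grad}.

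\section{Solutions with bounded doubling index}

Let $u_j$ be $\delta_j$-normalized, with $\delta_j\to0$, and bounded in $L^2(B_R)$. In flat coordinates the coefficients converge uniformly to $I$. By Caccioppoli's inequality a subsequence converges to a harmonic function $U$, weakly in $H^1(B_r^+)$ and strongly in $L^2(B_r^+)$ for every $r<R$. We write $u_j\to U$. Since $u_j^\pm$ converge weakly to $U^\pm$, the limit is dissipative on $P$. The Dirichlet and Neumann conditions pass to the limit. So does the Signorini condition, because the competitors $u_j+\eta(U-u_j)$, with cutoffs $0\le\eta\le1$, show that the convergence is then locally strong in $H^1$.

Call $z\in P$ a \emph{simple point} of $U$ if there are $r_i\to0$ and real numbers $c_i$ such that $c_iU(z+r_ix)$ converges in $L^2_{\rm loc}$ to $1$ or to $x_n$. The next lemma uses the iteration from De Silva and Savin's proof of the boundary Harnack principle \cite{DS}.

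\begin{lemma}\label{lem:sign}
If $u_j\to U$ and $z$ is a simple point of $U$, there is $\rho>0$ such that $S(u_j)\cap B_\rho(z)=\emptyset$ for all large $j$.
\end{lemma}

\begin{proof}
We work in flat coordinates and write $Q_r=\{|x'|<r,\ 0<x_n<r\}$. Suppose that a dissipative solution $w$ satisfies, for some $b>0$,
\begin{equation}\label{eq:iter}
w\ge-b\ \text{ in }Q_r,\qquad w\ge Kb\ \text{ in }Q_r\cap\{x_n\ge\tau r\}.
\end{equation}
Then $w^-\le C\tau^{1/2}b$ in $Q_{r/2}$, by \eqref{eq:DG}. Harnack's inequality gives $w+b\ge c_0Kb$ in $Q_{r/2}\cap\{x_n\ge\tau r/2\}$, with $c_0$ independent of the small number $\tau$. Fix $K=2/c_0$ and then $\tau$ with $C\tau^{1/2}\le c_0/2$. Now \eqref{eq:iter} holds with $r/2$ and $c_0b/2$ in place of $r$ and $b$. Iterating, $w>0$ on the axis of $Q_r$.

For suitable $r>0$ and $c\in\R$ and all large $j$, the function $w=c\,u_j(z+r\,\cdot)$ is as close as we wish in $L^2(Q_4)$ to $1$ or to $x_n$. By \eqref{eq:DG} and the interior H\"older estimate, $w\ge-\tau/(2K)$ in $Q_2$ and $w\ge\tau/2$ in $Q_2\cap\{x_n\ge\tau\}$. So \eqref{eq:iter} holds in every horizontal translate of $Q_1$ contained in $Q_2$, and $w>0$ in $Q_1$.
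\end{proof}

\begin{lemma}\label{lem:low}
Given $N_0>0$, $\alpha>n-2$ and $q\ge1$, there is $c>0$ such that the following holds for every $c$-normalized solution with $N(B_1)\le N_0$.

\emph{(i)} Some ball of radius $c$ centered in $M\cap B_1$ does not meet $S(u)$.

\emph{(ii)} If $u$ satisfies the Signorini, the Dirichlet or the Neumann condition, then $S(u)\cap\overline{B_1}$ is covered by finitely many $c$-children $B^i$ of $B_1$, of radii $\rho_i$, with
$\sum_i\rho_i^\alpha\,(1+N(B^i)^q)\le\frac12$.
\end{lemma}

\begin{proof}
Suppose that $u_j$ is a counterexample with $c=1/j$, normalized by $m(0,8)=1$. Then $m(0,4)\ge2^{-N_0}$, so by \eqref{eq:DG} a subsequence converges in $B_8^+$ to some $U\not\equiv0$.

(i) If the trace of $U$ is not zero on $P\cap B_{1/2}$, then the even extension of $U$ has there an $L^2$ Lebesgue point with nonzero value. That point is simple. Otherwise $U$ extends harmonically by odd reflection, and $\partial_nU\ne0$ at some point of $P\cap B_{1/2}$, which is again simple. Lemma \ref{lem:sign} gives a contradiction.

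(ii) We may assume that all $u_j$ satisfy the same boundary condition. The points of $P\cap\overline{B_1}$ that are not simple lie in a compact set $Z_0$ of dimension at most $n-2$. For the Signorini condition this is (F2). In the other two cases $Z_0$ is the zero set of the restriction to $P$ of $\partial_nU$, respectively $U$, which is analytic and nonzero. Property (F1) holds in all three cases, so the $L^2$ doubling constants of $U$ are bounded for centers in $P\cap\overline{B_2}$ and radii up to $4$. By \eqref{eq:DG} there is therefore $K=K(U)$ such that $\limsup_jN(B_\rho(z_j))<K$ for every fixed $\rho\le1/4$ and all $z_j\in M_j\cap\overline{B_1}$.

Cover $Z_0$ by finitely many open balls centered in $Z_0$, of radii $\rho_i\le1/4$, with $\sum\rho_i^\alpha(1+K^q)\le1/2$. The rest of $P\cap\overline{B_1}$ is compact and consists of simple points. By Lemma \ref{lem:sign}, our balls cover $S(u_j)\cap\overline{B_1}$ for large $j$, also after their centers are moved slightly onto $M_j\cap\overline{B_1}$. This is a contradiction.
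\end{proof}

\section{A substitute for the monotonicity formula}

When the doubling index is large we blow up the logarithm of the solution. Let $u_j$ be $\delta_j$-normalized, with $\delta_j\to0$, and let $k_j\to\infty$. Put $f_j=k_j^{-1}\log|u_j|$ in $\Omega_j$ and $f_j=-\infty$ elsewhere. By the compactness theorem for $\Gamma$-convergence, after passing to a subsequence there is an upper semicontinuous $f:B_{20}\to[-\infty,\infty]$ such that
\[
\limsup_jf_j(x_j)\le f(x)\ \text{ whenever }x_j\to x,\qquad f_j(x_j)\to f(x)\ \text{ for some }x_j\to x .
\]
We call $f$ a \emph{profile} of the sequence. It equals $-\infty$ on $\{x_n<0\}$.

A smooth function $\varphi$ is \emph{pseudoconvex} at a point if $\nabla\varphi\ne0$ there and
\[
D^2\varphi(e,e)+D^2\varphi(e',e')>0\qquad\text{for }e=\nabla\varphi/|\nabla\varphi|\text{ and all unit vectors }e'\perp e .
\]

\begin{theorem}[Maximum principle]\label{thm:max}
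Let $f$ be a profile, let $f(x_0)$ be finite, and let $\varphi$ be pseudoconvex at $x_0$. If $x_0\in P$, assume also that $\partial_n\varphi(x_0)>0$. Then $f+\varphi$ does not have a local maximum at $x_0$.
\end{theorem}

The proof needs two lemmas. The first is the classical Carleman inequality, written for weights whose convexity varies from point to point.

\begin{lemma}\label{lem:carl}
For each $\Lambda\ge1$ there are $c_1,C>0$ with the following property. Let $O$ be open, $k>0$, $\Psi\in C^3(O)$ and $0<\mu\in C^1(O)$. With $e=\nabla\Psi/|\nabla\Psi|$, assume that for all unit $e'\perp e$
\begin{gather}
k/\Lambda\le|\nabla\Psi|\le\Lambda k,\qquad|D^2\Psi|\le\Lambda\mu,\qquad D^2\Psi(e,e)+D^2\Psi(e',e')\ge2\mu,\label{eq:c1}\\
|a-I|+\frac{k|\nabla a|}{\mu}+\frac{\mu}{k^2}+\frac{|D^3\Psi|+|\nabla\mu|}{k\mu}\le c_1 .\label{eq:c2}
\end{gather}
Then $k^2\int\mu\,e^{2\Psi}w^2\le C\int e^{2\Psi}(Lw)^2$ for all $w\in H^2$ with compact support in $O$.
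\end{lemma}

\begin{proof}
Put $v=e^\Psi w$, $X=a\nabla\Psi$, $Q=X\cdot\nabla\Psi$, $b=D^2\Psi(e,e)-\mu$ and $g=\Delta\Psi+2b$. Then
\[
e^\Psi Lw=A_1+A_2+(g-\dv X)v,\qquad A_1=Lv+Qv,\quad A_2=-2X\cdot\nabla v-gv .
\]
Integration by parts gives
\begin{align*}
\int A_1A_2={}&\int 2a_{ij}\,\partial_iX_l\,\partial_jv\,\partial_lv-X_l\,\partial_la_{ij}\,\partial_iv\,\partial_jv+(g-\dv X)\,a\nabla v\cdot\nabla v\\
&+\int v\,a\nabla v\cdot\nabla g+\big(X\cdot\nabla Q-(g-\dv X)Q\big)v^2 .
\end{align*}
By \eqref{eq:c1} and \eqref{eq:c2} we have $DX=D^2\Psi+O(c_1\mu)$, $X\cdot\nabla Q=2D^2\Psi(\nabla\Psi,\nabla\Psi)+O(c_1\mu k^2)$ and $|\nabla g|\le Cc_1k\mu$. Writing $\mathcal D=\int\mu(|\nabla v|^2+k^2v^2)$, we obtain
\[
\int A_1A_2\ge2\int(D^2\Psi+bI)(\nabla v,\nabla v)+2\int\mu|\nabla\Psi|^2v^2-Cc_1\mathcal D .
\]
The form $D^2\Psi+bI$ is bounded by $C\mu$ and is at least $\mu$ on $e^\perp$. Its value at $\nabla v$ is therefore at least $\frac\mu2|\nabla v|^2-C\mu(\partial_ev)^2$. Also $k|\partial_ev|\le C(|A_2|+\mu|v|+c_1k|\nabla v|)$, so $\int\mu(\partial_ev)^2\le Cc_1(\int A_2^2+\mathcal D)$. For small $c_1$ it follows that
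\[
\int(A_1+A_2)^2\ge2\int A_1A_2+\int A_2^2\ge c\,\mathcal D .
\]
The remaining term satisfies $\int(g-\dv X)^2v^2\le C\int\mu^2v^2\le Cc_1\mathcal D$ and can be absorbed.
\end{proof}

The second lemma says that a dissipative solution cannot be a wave bound to the boundary.

\begin{lemma}\label{lem:liou}
Let $U$ be harmonic in $\{x_n>0\}$, locally in $H^1$ up to $P$, and dissipative on $P$. Suppose that for some $\zeta'\in\R^{n-1}$ and $t>0$
\[
\int_{\{x_n>0\}}(1+|x'|)^{-n}e^{2\zeta'\cdot x'+2tx_n}U^2<\infty .
\]
Then $U\equiv0$.
\end{lemma}

\begin{proof}
Write $y=x_n$ and $V=e^{\zeta'\cdot x'}U$. By interior estimates, $V$ and all its derivatives are $O((1+|x'|)^{n/2}e^{-ty})$ on each set $\{y\ge y_0>0\}$. The Fourier transform in $x'$ is a tempered distribution and satisfies
\[
\widehat V_{yy}=\lambda^2\widehat V,\qquad\text{where }\lambda(\xi)^2=(\xi+i\zeta')\cdot(\xi+i\zeta'),\quad\mathrm{Re}\,\lambda\ge0 .
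\]
For $Y>y$ we have, locally in $\xi$,
\[
\widehat V(y)=\cosh(\lambda(Y-y))\,\widehat V(Y)-\lambda^{-1}\sinh(\lambda(Y-y))\,\widehat V_y(Y).
\]
The two multipliers are entire functions of $\lambda^2$. On a compact subset of $\{\mathrm{Re}\,\lambda<t\}$, they and their $\xi$-derivatives are $O(e^{t'Y})$ for some $t'<t$. Letting $Y\to\infty$ shows that $\widehat V=0$ on $\{\mathrm{Re}\,\lambda<t\}$. On $\{\mathrm{Re}\,\lambda>0\}$ the function $\lambda$ is smooth, and $(\widehat V_y+\lambda\widehat V)(y)=e^{-\lambda(Y-y)}(\widehat V_y+\lambda\widehat V)(Y)\to0$. Consequently
\[
V_y=-p(D)V,\qquad p=\chi(\mathrm{Re}\,\lambda)\,\lambda+(1-\chi(\mathrm{Re}\,\lambda))\,t,
\]
where $0\le\chi\le1$ is smooth, vanishes on $[0,t/2]$ and equals $1$ on $[3t/4,\infty)$. The symbol $p$ is smooth, $\mathrm{Re}\,p\ge t/2$, and its derivatives of positive order are bounded.

Let $\omega=(1+\epsilon^2|x'|^2)^n$, $W=V/\omega$ and $I(y)=\int W^2\,dx'$. Since $\omega$ is a polynomial, Leibniz' formula $p(D)(\omega W)=\sum_l\frac1{l!}D^l\omega\;p^{(l)}(D)W$ has finitely many terms, and $|D^l\omega|\le C\epsilon\omega$ for $l\ne0$. If $\epsilon$ is small, we get
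\[
I'(y)\le-(t-C\epsilon)I(y)\le-\tfrac t2I(y)\qquad\text{for all }y>0 .
\]
Now let $\varrho=e^{2\zeta'\cdot x'}\omega^{-2}$, so that $I=\int\varrho\,U^2dx'$ and $|\nabla\varrho|\le C\varrho$. Caccioppoli's inequality on unit balls gives $\int_{\{y<1\}}\varrho(U^2+|\nabla U|^2)<\infty$. We may therefore take $\eta=(1-y/h)^+\varrho$, $0<h<1$, in \eqref{eq:energy}. This yields
\[
0\ge\int\big(\eta|\nabla U|^2+U\,\nabla_{x'}U\cdot\nabla_{x'}\eta\big)-\frac1{2h}\int_0^hI'\ge\Big(\frac t{4h}-C\Big)\int_0^hI ,
\]
with $C$ independent of $h$. For small $h$ we conclude that $U=0$ in $\{y<h\}$, hence everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:max}]
Suppose that $f+\varphi$ has a local maximum at $x_0$. We may assume that its value is $0$ and, subtracting $|x-x_0|^4$ from $\varphi$, that it is strict. In this proof balls with no indicated center are centered at $x_0$, and we often omit the index $j$. Fix $\rho$ so small that the hypotheses on $\varphi$ hold on $\overline{B_\rho}$ and $f+\varphi<0$ on $\overline{B_\rho}\setminus\{x_0\}$. Put
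\[
v=e^{k\varphi}u,\qquad\mathcal E=\int_{B_\rho\setminus B_{\rho/2}}v^2 .
\]
Then $\mathcal E\le e^{-ck}$ for large $j$. We shall prove that
\begin{equation}\label{eq:goal}
\int_{B_{\rho/2}}v^2\le Ce^{C\sqrt k}\,\mathcal E .
\end{equation}
By \eqref{eq:DG} on balls of radius $1/k$, this gives $|v|\le e^{-c'k}$ in $B_{\rho/4}$, which contradicts $(f+\varphi)(x_0)=0$.

Let $\chi$ be a cutoff that equals $1$ on $B_{2\rho/3}$ and is supported in $B_{3\rho/4}$. Caccioppoli's inequality on balls of radius $1/k$ bounds the integral of $e^{2k\varphi}|\nabla u|^2$ over a set by $Ck^2$ times the integral of $v^2$ over its $1/k$-neighborhood. If $x_0\notin P$, we take $\rho$ smaller than the distance to $P$. Then \eqref{eq:goal} follows from Lemma \ref{lem:carl} with $\Psi=k\varphi$, $\mu=ck$ and $w=\chi u$. From now on $x_0\in P$.

\emph{Step 1: reduction to a layer of width $1/k$.} Let $\gamma_d$ be the mollification of $\gamma$ at scale $d$. Define the regularized distance $d(x)$ in $\Omega$ by $x_n=d+\gamma_d(x')$. Implicit differentiation gives
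\[
|\nabla d-e_n|+d\,|D^2d|+d^2|D^3d|\le C\delta .
\]
Put $s=kd$ and $\Psi=k\varphi-\sqrt s$. Then
\[
\nabla\Psi=k\big(\nabla\varphi-\tfrac12s^{-1/2}\nabla d\big),\qquad D^2\Psi=kD^2\varphi+k^2s^{-3/2}\big(\tfrac14e_n\otimes e_n+O(\delta)\big).
\]
On $O=B_\rho\cap\{s>T\}$, with $T$ large, the direction $e$ of $\nabla\Psi$ is close to that of $\nabla\varphi$. In particular $e\cdot e_n\ge c>0$. So \eqref{eq:c1} holds for large $j$ with $\mu=c(k+k^2s^{-3/2})$, where $c$ and $\Lambda$ do not depend on $T$ or $j$. Since $|D^3\Psi|+|\nabla\mu|\le C(k+k^3s^{-5/2})$, the left side of \eqref{eq:c2} is at most $C(\delta+1/k+1/T)$. Fix $T\ge2$ so that \eqref{eq:c2} holds for large $j$.

Apply Lemma \ref{lem:carl} to $w=\chi\,\vartheta(s)\,u$, where $\vartheta=0$ for $s\le2T$ and $\vartheta=1$ for $s\ge3T$. We have $|\nabla(\chi\vartheta)|\le Ck$, $|L(\chi\vartheta)|\le Ck^2$ and $k^2\mu e^{2\Psi}\ge ck^4e^{-3\sqrt s}e^{2k\varphi}$. The result is
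\begin{equation}\label{eq:layer}
J\le C(J_0+\mathcal E),\qquad\text{where }J=\int_{B_{\rho/2}}e^{-3\sqrt s}v^2,\quad J_0=\int_{B_{\rho/2}\cap\{s<4T\}}v^2 .
\end{equation}

\emph{Step 2: the layer.} We claim that for each $\epsilon>0$ there is $R$ such that, for all large $j$ and all $z\in M\cap B_{2\rho/3}$,
\begin{equation}\label{eq:cell}
\int_{B_{8T/k}(z)}v^2\le\epsilon\int_{B_{R/k}(z)}(1+k|x-z|)^{-n}e^{-3\sqrt s}\,v^2 .
\end{equation}
If not, \eqref{eq:cell} fails along a subsequence, at points $z_j$, with $R_j\to\infty$ and $R_j/k_j\to0$. Consider $c_ju_j(z_j+x/k_j)$, with $c_j$ chosen so that the left side of \eqref{eq:cell} becomes $1$ in the new variables. These functions are bounded in $L^2$ on every bounded set. As in Section 3, a subsequence converges to a dissipative harmonic function $U\not\equiv0$ in the half space. Meanwhile $s\to x_n$ and $k_j(\varphi(z_j+x/k_j)-\varphi(z_j))\to\zeta\cdot x$ locally uniformly, with $\zeta_n>0$. By Fatou's lemma,
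\[
\int(1+|x|)^{-n}e^{-3\sqrt{x_n}}e^{2\zeta\cdot x}U^2\le1/\epsilon .
\]
This contradicts Lemma \ref{lem:liou} with $t=\zeta_n/2$, and the claim is proved.

Sum \eqref{eq:cell} over a maximal $1/k$-separated subset of $M\cap B_{2\rho/3}$. Since $M$ has dimension $n-1$, the sums $\sum_z(1+k|x-z|)^{-n}$ are bounded by a dimensional constant. Hence $J_0\le C\epsilon(J+\mathcal E)$. For small $\epsilon$, \eqref{eq:layer} now gives $J\le C\mathcal E$, which implies \eqref{eq:goal}.
\end{proof}

We apply the theorem to perturbations of the limiting Carleman weight $-\log|x|$ (see \cite{KSU}). Let $p>0$, and let $h$ be smooth near a compact set $K\not\ni0$, with
\begin{equation}\label{eq:planes}
D^2h(\hat x,\hat x)+D^2h(e',e')>0\qquad\text{on }K,\text{ for }\hat x=x/|x|\text{ and all unit }e'\perp x .
\end{equation}
\emph{Then $-p\log|x|+\epsilon h$ is pseudoconvex on $K$ for small $\epsilon>0$.} Indeed, its gradient has direction $e=-\hat x+O(\epsilon)$. For unit $e'\perp e$, the logarithm contributes $2p|x|^{-2}\big((e\cdot\hat x)^2+(e'\cdot\hat x)^2-1\big)\ge-C\epsilon^2$, while $\epsilon h$ contributes at least $c\epsilon$.

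\begin{corollary}\label{cor:convex}
Let $f$ be a profile of solutions with $m_j(0,8)=1$ and $N_j(B_1)\le k_j$, and let $F(x,r)=\max_{\overline{B_r(x)}}f$. For $x\in P\cap\overline{B_2}$, the function $F(x,r)$ is finite and convex in $\log r$ for $0<r<8$, and its slope is at most $1$ for $r<4$. It is continuous in $(x,r)$, and $k_j^{-1}\log m_j(x_j,r_j)\to F(x,r)$ whenever $x_j\to x$ and $r_j\to r\in(0,8)$.
\end{corollary}

\begin{proof}
Choose $x_j\in M_j\cap B_2$ converging to $x$. Then $m_j(x_j,8)\le2^{k_j}m_j(x_j,4)\le2^{k_j}$, so $f\le\log2$ in $B_8(x)$. On a closed annulus centered at $x$, apply Theorem \ref{thm:max} with
\[
\varphi(y)=-p\log|y-x|+\epsilon(|y-x|^2+y_n),
\]
for which $\partial_n\varphi=\epsilon$ on $P$. Letting $\epsilon\to0$, we get for all $p>0$ and $0<r_1<r<r_2<8$
\[
F(x,r)-p\log r\le\max_{i=1,2}\big(F(x,r_i)-p\log r_i\big).
\]
Thus $F(x,\cdot)$ is either identically $-\infty$, or finite and convex in $\log r$. The first case is excluded for $x=0$ because $F(0,4)\ge-\log2$, and then for every $x$ because $B_4(x)\supset B_2$. Continuity in $r$ and inclusions between balls give the joint continuity and the convergence. Finally $F(x,r)\le F(x,4)+\log2$ for all $r<8$, which bounds the slope.
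\end{proof}

\begin{corollary}[Almost monotonicity]\label{cor:mono}
For each $\epsilon>0$ there are $\delta,N_1>0$ such that, for every $\delta$-normalized solution and every $\epsilon$-child $B$ of $B_1$,
\[
N(B)\le(1+\epsilon)\max(N(B_1),N_1).
\]
\end{corollary}

\begin{proof}
Otherwise take counterexamples with $\delta=1/j$ and $N_1=j$, and set $k_j=\max(N_j(B_1),j)$. A profile then satisfies $F(x,8\rho)-F(x,4\rho)\ge(1+\epsilon)\log2$ for some $x\in P\cap\overline{B_2}$ and $\rho\in[\epsilon,1/2]$. This contradicts Corollary \ref{cor:convex}.
\end{proof}

\section{Blowup estimates for large doubling index}

The result of this section is the counterpart of Lemma \ref{lem:low}.

\begin{theorem}\label{thm:high}
For each $\alpha>n-2$ there are $q\ge1$ and $c,\delta,N_0>0$ with the following property. If $u$ is $\delta$-normalized and $N(B_1)\ge N_0$, then $M\cap\overline{B_1}$ is covered by finitely many $c$-children $B^i$ of $B_1$, of radii $\rho_i$, with
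\[
\sum_i\rho_i^\alpha\,\big(1+N(B^i)^q\big)\le\tfrac12N(B_1)^q .
\]
\end{theorem}

Let $f$ and $F$ be as in Corollary \ref{cor:convex}. The points at which the doubling index does not drop form the compact set
\[
Z=\{x\in P\cap\overline{B_1}:\ F(x,r)-\log r\text{ is constant for }0<r\le4\}.
\]

\begin{lemma}\label{lem:simplex}
For each $w\in(0,1)$ there is $\ell_0>0$ such that, if $B$ is a ball of radius $\ell\le\ell_0$, the convex hull of $Z\cap B$ contains no $(n-1)$-dimensional disc of radius $w\ell$. Consequently $Z$ has Hausdorff dimension at most $n-2$.
\end{lemma}

\begin{proof}
Let $\sigma>0$ be small, depending on $w$, and let $\ell_0=\sigma^2$. Suppose that there is such a disc, centered at $x_0$ and parallel to $\{x_n=0\}$. Subtract a constant from $f$ so that $F(x_0,1)=0$. The bound on the slope gives
\begin{equation}\label{eq:lower}
F(x_0,r)\ge\log r\qquad\text{for }r\le1 .
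\end{equation}
For $z\in Z\cap B$ it also gives $F(z,1)\le F(x_0,1+2\ell)\le2\ell$. Hence $f(y)\le\log|y-z|+2\ell$ for $|y-z|\le4$.

Put $R=\ell/\sigma$ and $g(x)=f(x_0+Rx)-\log R$. For each $x$ there is $z\in Z\cap B$ with $x\cdot(z-x_0)\ge w\ell|x'|$. Using this $z$ we find
\begin{equation}\label{eq:g}
g(x)\le\tfrac12\log\big(|x|^2-2\sigma w|x'|+4\sigma^2\big)+2\sigma^2\qquad\text{for }|x|\le e^3 .
\end{equation}
Write $t=\log|x|$ and $\theta=|x_n|/|x|$. On the annulus $A=\{|t|\le3\}$, \eqref{eq:g} implies
\[
g\le t-\sigma w|x'|/|x|^2+C\sigma^2 .
\]
This is a gain of order $\sigma$ away from the $x_n$ axis, and the maximum principle will carry it to the axis. Let
\[
h=(2-\theta)\cos(t/2),\qquad\epsilon=e^{-3}\sigma w/4,\qquad G=g-t+\epsilon h .
\]
On $A\cap\{\theta\le1/2\}$ we have $\sigma w|x'|/|x|^2\ge2\epsilon\ge\epsilon h$, so $G\le C\sigma^2$ there. On the spheres $|t|=3$ we have $h<1/4$, so $G\le\epsilon/4+C\sigma^2$ there.

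The left side of \eqref{eq:planes} is the Laplacian of the restriction of $h$ to a $2$-plane through the origin. Along any great circle, $\theta''=-\theta$ where $\theta>0$. So this Laplacian equals
\[
|x|^{-2}\Big(\theta-\frac{2-\theta}4\Big)\cos(t/2),
\]
which is positive on $A\cap\{\theta\ge1/2\}$. For small $\sigma$ the weight $-t+\epsilon h$ is therefore pseudoconvex on this set, and Theorem \ref{thm:max} gives $G\le\epsilon/4+C\sigma^2$ on all of $A$.

For $1/2\le|x|\le1$ we have $h>3/4$, so $g\le-\epsilon/2+C\sigma^2<0$ if $\sigma$ is small. For $|x|\le1/2$, \eqref{eq:g} gives $g<0$ directly. Thus $F(x_0,R)<\log R$, contradicting \eqref{eq:lower}.

By John's ellipsoid theorem, $Z\cap B$ now lies within distance $Cw\ell$ of an $(n-2)$-plane. It is thus covered by $Cw^{2-n}$ balls of radius $w\ell$, with $C=C(n)$. Iterating gives $\dim Z\le n-2+\log C/\log(1/w)$, and we let $w\to0$.
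\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:high}]
We first show that there is $c>0$ for which the following holds. If $u$ is $c$-normalized and $N=N(B_1)\ge1/c$, then $M\cap\overline{B_1}$ is covered by at most $1/c$ balls $B^i$, which are $c$-children of $B_1$, such that
\begin{equation}\label{eq:drop}
\sum_{i:\ N(B^i)>(1-c)N}\rho_i^\alpha\le\frac1{16}.
\end{equation}
Otherwise take counterexamples $u_j$ with $c=1/j$ and $m_j(0,8)=1$, and let $f$ be a profile with $k_j=N_j(B_1)$. By Lemma \ref{lem:simplex} we can cover $Z$ by finitely many open balls centered in $Z$, of radii at most $1/2$, with $\sum\rho_i^\alpha\le1/16$.

If $z\in(P\cap\overline{B_1})\setminus Z$, then $F(z,2r)-F(z,r)<\log2$ for some $r\le2$. By continuity and convexity there are $c_z>0$ and $\rho_z\in(0,1/2]$ such that
\[
F(x,8\rho_z)-F(x,4\rho_z)\le(1-c_z)\log2\qquad\text{for }x\in P,\ |x-z|\le2\rho_z .
\]
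Finitely many of the balls $B_{\rho_z}(z)$ complete our family to a cover of $P\cap\overline{B_1}$. Move the centers slightly onto $M_j\cap\overline{B_1}$. For large $j$ the balls cover $M_j\cap\overline{B_1}$, and by Corollary \ref{cor:convex} those of the second kind have doubling index at most $(1-c_z/2)k_j$. So $u_j$ is not a counterexample for large $j$, and \eqref{eq:drop} is proved.

Choose $q$ with $(1-c)^q\le c/8$, and then $\epsilon\le c$ with $(1+\epsilon)^q\le2$. Take $\delta\le c$ and $N_1$ from Corollary \ref{cor:mono}, and let $N_0=\max(N_1,4/c)$. For $N\ge N_0$ we get
\[
\sum_i\rho_i^\alpha\big(1+N(B^i)^q\big)\le\frac1c+\frac{(1+\epsilon)^q}{16}N^q+\frac{(1-c)^q}{c}N^q\le\frac12N^q .\qedhere
\]
\end{proof}

\section{Proof of Theorem 1}

The following lemma holds equally for the Dirichlet and Neumann conditions.

\begin{lemma}\label{lem:count}
For each $\alpha>n-2$ there are $\delta,q,C>0$ such that, if $u$ is a $\delta$-normalized solution of the Signorini problem and $0<r<1$, then $S(u)\cap\overline{B_1}$ is covered by at most $C(1+N(B_1)^q)\,r^{-\alpha}$ balls of radius $r$.
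\end{lemma}

\begin{proof}
Take $q$ and $N_0$ from Theorem \ref{thm:high}, and use them in Lemma \ref{lem:low}(ii). Let $c$ and $\delta$ be small enough for both results. Give a ball $B$ of radius $\rho$ the weight $\rho^\alpha(1+N(B)^q)$. Whatever the value of $N(B)$, the set $S(u)\cap\overline B$ is covered by $c$-children of $B$ whose total weight is at most half the weight of $B$. Start from $B_1$ and replace each ball by its children until all radii are at most $r$. The final balls have radii at least $cr$, and their total weight is at most $1+N(B_1)^q$.
\end{proof}

Since $S(u)$ contains the free boundary, this proves part (a).

For part (b), let $0$ be a free boundary point, with $a(0)=I$ and $\nabla\gamma(0)=0$. The rescalings of $u$ at scale $r$ are $\delta(r)$-normalized with $\delta(r)\to0$. For every $\epsilon>0$, Corollary \ref{cor:mono} gives $N(B_{2^{-i}})\le C_\epsilon(1+\epsilon)^i$. Summing over $i$ and using \eqref{eq:DG}, we obtain in flat coordinates
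\begin{equation}\label{eq:subexp}
I(r):=\int_{B_r^+}u^2\ge\exp(-C_\epsilon r^{-\epsilon})\qquad\text{for every }\epsilon>0 .
\end{equation}
In these coordinates $u$ solves the Signorini problem on $P$ with coefficients $\tilde a$ such that $|\tilde a(x)-\tilde a(0)|\le C|x|^\beta$, and $\tilde a(0)$ is the identity. The bound \eqref{eq:subexp} is enough to start a perturbative argument.

\begin{lemma}\label{lem:freq}
There is $\lambda\in[0,\infty)$ such that $I(tr)/I(r)\to t^\lambda$ as $r\to0$, for every $t>0$.
\end{lemma}

\begin{proof}
Put
\[
r_j=j^{-4/\beta},\qquad h_j=\log(r_j/r_{j+1}),\qquad I_j=I(r_j),\qquad\lambda_j=h_j^{-1}\log(I_j/I_{j+1})\ge0 .
\]
The sequence $h_j$ is decreasing and comparable to $1/j$. We claim that for large $j$
\begin{equation}\label{eq:step}
\lambda_{j-1}h_{j-1}\le1\ \text{ and }\ \lambda_jh_j\le1\qquad\Longrightarrow\qquad\lambda_{j+1}\le\lambda_j+Cj^{-2}.
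\end{equation}
Let $U$ solve the Signorini problem for the Laplacian in $B^+_{r_j}$, with $U=u$ on the spherical part of the boundary. Adding the two variational inequalities gives $\|\nabla(u-U)\|\le Cr_j^\beta\|\nabla u\|$ in $L^2(B_{r_j}^+)$. By the Poincar\'e and Caccioppoli inequalities,
\[
\|u-U\|_{L^2(B^+_{r_j})}\le Cj\,r_j^\beta\,I_{j-1}^{1/2}\le Cj^{-3}I_j^{1/2}.
\]
Write $\tilde I_i=\int_{B_{r_i}^+}U^2$. Since $I_{j+1}\ge I_j/e$, we get $|\log(\tilde I_i/I_i)|\le Cj^{-3}$ for $i=j,j+1$. By (F1),
\[
h_{j+1}^{-1}\log(\tilde I_{j+1}/\tilde I_{j+2})\le h_j^{-1}\log(\tilde I_j/\tilde I_{j+1}).
\]
In particular $\tilde I_{j+2}\ge cI_j$, so $|\log(\tilde I_i/I_i)|\le Cj^{-3}$ for $i=j+2$ as well. Substituting in the last display proves \eqref{eq:step}.

By \eqref{eq:subexp} we have $-\log I_j\le Cj^{1/2}$. Hence there are arbitrarily large $j_0$ with $\log(I_{j_0-1}/I_{j_0+1})\le1/2$. For such $j_0$, induction with \eqref{eq:step} shows that $\lambda_j\le\lambda_{j_0}+C/j_0$ and $\lambda_jh_j\le1$ for all $j\ge j_0$. The conclusion of \eqref{eq:step} then holds for all $j\ge j_0$, so $\lambda_j$ has a finite limit $\lambda$. Since $I$ is monotone and $h_j\to0$, the lemma follows.
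\end{proof}

By Lemma \ref{lem:freq}, the functions $u(rx)/(r^{-n}I(r))^{1/2}$ are bounded in $L^2$ on bounded sets as $r\to0$. Every limit $U$ solves the Signorini problem for the Laplacian in the half space and satisfies $\int_{B_t^+}U^2=t^\lambda$ for all $t$. By (F1) it is homogeneous of degree $\kappa=(\lambda-n)/2$. Since $0\in S(u)$, Lemma \ref{lem:sign} shows that $U$ is neither a constant nor a multiple of $x_n$. By (F3), $\kappa=3/2$ or $\kappa\ge2$, and Theorem \ref{thm:main} is proved.

\section{Proofs of Theorems 2 and 3}

\begin{proof}[Proof of Theorem \ref{thm:uc}]
Apply Theorem \ref{thm:high} with $\alpha=n-3/2$, and decrease $\delta$ so that Lemma \ref{lem:low}(i) holds for the resulting $N_0$. Call a ball \emph{low} if its doubling index is at most $N_0$. Start from any small ball $B$ centered on $M$, and repeatedly replace the balls that are not low by their children. The sum of the $\alpha$-th powers of the radii in generation $j$ is at most $C2^{-j}$. So $\mathcal H^\alpha$-almost every point of $M\cap B$ lies in a low ball that is not larger than $B$. Hence almost every $x\in M$ lies in arbitrarily small low balls. By Lemma \ref{lem:low}(i), such an $x$ is not a density point of $S(u)$. Therefore $S(u)$ has zero surface measure.

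Near a point of $M\setminus S(u)$, the function $|u|$ is a positive solution in a small Lipschitz subdomain whose boundary contains a piece of $M$. By the maximum principle $|u|\ge cG$ near that piece, where $G$ is the Green function of the subdomain with a fixed pole. For small $t$, $G(x+te_n)$ is comparable to $t^{2-n}\omega(B_t(x))$, where $\omega$ is the elliptic measure. For Lipschitz coefficients in a Lipschitz domain, $\omega$ and surface measure are mutually absolutely continuous. For these two facts see \cite{K}. It follows that $\liminf_{t\to0}|u(x+te_n)|/t>0$ for almost every $x$ in that piece of $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:grad}]
We repeat the arguments above without a boundary. A normalized solution is now a nonconstant solution in $B_{20}$ with $|a-I|+|\nabla a|\le\delta$. The sets of centers $M$ and $P$ are replaced by $\R^n$, and $|u|$ is replaced by $|\nabla u|$ in the definitions of $m$, $N$ and profiles.

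Theorem \ref{thm:max} remains true. Suppose that $f+\varphi$ has a local maximum equal to $0$ at $x_0$. Take a small closed box around $x_0$ in a coordinate system in which $\varphi$ is one of the coordinates. Let $c_j$ be the value of $u_j$ at a point of the face where $\varphi$ is largest. Integrating $\nabla u_j$ along paths on which $\varphi$ is nondecreasing gives $|u_j-c_j|\le e^{-k_j(\varphi+o(1))}$ in the box. So a profile $g$ of $u_j-c_j$, in the original sense, satisfies $g+\varphi\le0$ near $x_0$. The gradient estimate on balls of radius $1/k_j$ gives $g(x_0)\ge f(x_0)$. This contradicts the interior case of Theorem \ref{thm:max}.

Corollaries \ref{cor:convex} and \ref{cor:mono}, Lemma \ref{lem:simplex} and Theorem \ref{thm:high} now follow with the same proofs; in Lemma \ref{lem:simplex} one first rotates the disc into the horizontal position. In the proof of Lemma \ref{lem:low}(ii), the functions $u_j-u_j(0)$ converge locally in $C^1$ to a nonconstant harmonic function, whose critical set has dimension at most $n-2$. That lemma therefore holds with $\{|\nabla u|<c\,m(0,8)\}$ in place of $S(u)$.

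Let $u$ be $\delta$-normalized with $\delta$ small, and let $E\subset B_1$ satisfy $\mathcal H^\alpha_\infty(E)\ge m_0$. Put $W(B)=1+N(B)^q$. Iterating the two covering results, we get a tree of balls in which generation $j$ satisfies
\[
\sum\rho^\alpha W(B)\le2^{-j}W(B_1).
\]
Mark the balls of generation $j$ for which $W(B)>K(2/3)^jW(B_1)$. Their radii, over all generations, satisfy $\sum\rho^\alpha\le4/K$. If $K=K(m_0,\alpha)$ is large, some $x\in E$ lies in no marked ball.

Follow a maximal branch $B^0=B_1,B^1,\dots$ of balls $B^j=B_{r_j}(z_j)$ containing $x$. Since $1\le W(B^j)\le K(2/3)^jW(B_1)$, the branch is finite and
\[
\sum_j\big(1+N(B^j)\big)\le2\sum_jW(B^j)^{1/q}\le C\big(1+N(B_1)\big).
\]
The last ball $B^J$ has no child containing $x$, so $|\nabla u(x)|\ge c\,m(z_J,8r_J)$. Corollary \ref{cor:mono}, applied to a bounded number of balls centered at $z_j$ and at $z_{j+1}$, gives
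\[
m(z_j,8r_j)\le e^{C(1+N(B^j))}\,m(z_{j+1},8r_{j+1}).
\]
Multiplying these inequalities, we get $m(0,8)\le e^{C(1+N(B_1))}\sup_E|\nabla u|$. Since $2^{N(B_1)}\le m(0,10)/m(0,2)$, we conclude that
\begin{equation}\label{eq:local}
m(0,2)\le C\Big(\sup_E|\nabla u|\Big)^\theta m(0,10)^{1-\theta}.
\end{equation}

In the setting of the theorem, cover $B_1$ by a bounded number of small ellipsoids, each of which is mapped affinely to the unit ball of a normalized solution. One of them contains a part of $E$ whose content is bounded below, and \eqref{eq:local} applies there. We then apply \eqref{eq:local} along chains of overlapping ellipsoids, with the overlaps in the role of $E$, to reach all of $B_1$.
\end{proof}

\end{document}
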